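\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{comm}[thm]{Comment}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\ord}{ord}

\title{Sharp Kakeya bounds over $\Z/N\Z$ for general $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a Kakeya set in $(\Z/N\Z)^n$ has at least $N^n/\Lambda(N)^{n-1}$ points, where $\Lambda(N)$ is the mean value of $\gcd(t,N)$. For $N=p^k$ this lowers the loss $k^n$ in Dhar's theorem~\cite{Dhar} to $k^{n-1}$. We prove that this is the true order for all $p$ and $k$, and find the leading constant along an infinite sequence of $k$. The lower bound comes from an exact inequality: among families with one line in each direction $(1,u)$, the lines through a common point maximize every norm from $\ell^{n/(n-1)}$ upwards. This gives the best constant in the Kakeya maximal inequality for these directions, for all $N$ and $n$. The same inequalities hold over the finite quotients of the ring of integers of any non-archimedean local field.
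\end{abstract}

\section{Introduction}

This paper asks how much lines with distinct directions in $(\Z/N\Z)^n$ can overlap. Throughout, $n\ge 2$, $R=\Z/N\Z$, and $N=p_1^{k_1}\cdots p_r^{k_r}$ is the prime factorization of $N$.

\begin{define}[Directions, lines and slopes]
A vector in $R^n$ is \emph{primitive} if its coordinates generate the unit ideal. A \emph{direction} is a primitive vector $\omega$, taken up to multiplication by units. A \emph{line} in direction $\omega$ is a set $x+R\omega$. For $u\in R^{n-1}$, a line of \emph{slope} $u$ is a line in direction $(1,u)$, that is, a set $\{(t,a+tu): t\in R\}$ with $a\in R^{n-1}$.
\end{define}

\begin{define}[Kakeya sets]
Let $1\le m\le N$ be an integer. A set $S\subseteq R^n$ is \emph{$(m,\epsilon)$-Kakeya} if, for at least an $\epsilon$ fraction of the directions, some line in that direction has $m$ or more points in $S$. It is \emph{Kakeya} if it contains a line in every direction, and \emph{almost Kakeya} if it contains a line of every slope. We write $\kappa(N,n)$ for the least density $|S|/N^n$ of a Kakeya set.
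\end{define}

For prime $N$, Dvir~\cite{Dvir} proved that $\kappa(N,n)\ge 1/n!$. The method of multiplicities~\cite{SS,DKSS} improved the constant, and Bukh and Chao~\cite{BC} reached $(2-1/N)^{1-n}$, which is asymptotically sharp as $N\to\infty$. Ellenberg, Oberlin and Tao~\cite{EOT} raised the problem for prime powers, and Hickman and Wright~\cite{HW} conjectured that $\kappa(N,n)\ge c_{n,\epsilon}N^{-\epsilon}$ for all $N$. Dummit and Hablicsek~\cite{DH} had shown that $\kappa(p^k,2)\ge 1/(2k)$. The conjecture was proved for square-free $N$ by Dhar and Dvir~\cite{DD}, for prime powers by Arsovski~\cite{Ars}, and in general by Dhar.

\begin{thm}[Dhar~\cite{Dhar}]\label{thm:dhar}
For all $N$ and $n$,
$$\kappa(N,n)\ge\prod_{i=1}^r\bigl(2(k_i+\lceil\log_{p_i}n\rceil)\bigr)^{-n}.$$
If every $p_i$ exceeds $n$, then $\kappa(N,n)\ge\prod_i((k_i+1)(1+n/p_i))^{-n}$. On the other hand, $\kappa(p^k,n)\le(1-1/p)^{-n}k^{1-n}$ when $p\ge3$ and $k=1+p+\dots+p^s$.
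\end{thm}

Dhar~\cite{DharMax} later proved $(m,\epsilon)$-Kakeya bounds and maximal estimates for general $N$, with further logarithmic losses. Salvatore~\cite{Sal} treated the rings $\F_q[x]/\langle x^k\rangle$. All these lower bounds lose at least a factor $k^n$, whereas the construction saves only $k^{n-1}$. As far as we know, this gap has remained for every $n\ge3$. We close it. The answer is expressed by the following sums.

\begin{define}[The quantities $g$, $W$, $\Lambda$ and $\theta_p$]
For $t\in R$ let $g(t)=\gcd(t,N)$, so that $g(0)=N$. For $0\le m\le N$ let $W(m)$ be the sum of the $m$ largest of the $N$ numbers $g(t)$. Put
$$\Lambda(N)=\frac{W(N)}{N}=\prod_{i=1}^r\Bigl(1+k_i\Bigl(1-\frac1{p_i}\Bigr)\Bigr),\qquad \theta_p=1+\frac1p+\dots+\frac1{p^{n-1}}.$$
\end{define}

\begin{thm}[Kakeya set bounds over $\Z/N\Z$]\label{thm:set}
Every almost Kakeya set $S\subseteq R^n$, and in particular every Kakeya set, satisfies
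$$|S|\ge \frac{N^n}{\Lambda(N)^{n-1}}.$$
Every $(m,\epsilon)$-Kakeya set satisfies
$$|S|\ge \epsilon\, m^n\Bigl(\frac{N}{W(m)}\Bigr)^{n-1}\ge\frac{\epsilon\, m^n}{\Lambda(N)^{n-1}}.$$
\end{thm}

Since $\Lambda(p^k)<k+1$, this is stronger than both lower bounds in Theorem~\ref{thm:dhar}. For prime $N$ the first inequality is the theorem of Bukh and Chao. For $N=p^k$ we have $W(m)/N\le 1+(1-1/p)\lceil\log_pm\rceil$, so the loss in the second inequality is controlled by $m$ rather than by $k$.

The first inequality is sharp up to a factor $2^n$ for each prime divisor of $N$. For infinitely many $N$ it cannot be improved at all.

\begin{thm}[Small Kakeya sets over $\Z/N\Z$]\label{thm:con}
\leavevmode
\begin{enumerate}
\item[(a)] For all $N$ and $n$ we have $\kappa(N,n)\le\Lambda(N)^{1-n}\prod_{i=1}^r 2^{n-1}\theta_{p_i}\le 2^{nr}\Lambda(N)^{1-n}$.
\item[(b)] If each $k_i$ has the form $p_i+p_i^2+\dots+p_i^{s_i}$, then $R^n$ contains an almost Kakeya set with exactly $N^n/\Lambda(N)^{n-1}$ points.
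\end{enumerate}
\end{thm}

In particular $\kappa(p^k,n)$ is comparable to $k^{1-n}$, with constants that depend only on $n$. In $\mathbb{R}^n$ the analogous order $|\log\delta|^{1-n}$ is attained by constructions of Keich~\cite{Keich} for $n=2$, and of Fern\'andez-Delgado and de la Salle~\cite{FS} and Altaf~\cite{Altaf} for all $n$. We know of no matching lower bound there for $n\ge3$.

The directions that are not of the form $(1,u)$ contribute one more factor $\theta_p$, and this yields the leading constant.

\begin{thm}[The leading constant over $\Z/p^k\Z$]\label{thm:const}
For every prime $p$ and every $k\ge1$,
$$\kappa(p^k,n)\ge\frac{(1-1/k)\,\theta_p}{\bigl(1+(1-1/p)(k+\log_pk)\bigr)^{n-1}}.$$
If $k=1+p+\dots+p^s$, then $\kappa(p^k,n)\le\theta_p\,((1-1/p)k)^{1-n}$. Consequently
$$\liminf_{k\to\infty}\,k^{n-1}\kappa(p^k,n)=\frac{1-p^{-n}}{(1-1/p)^n}.$$
\end{thm}

Both lower bounds are consequences of the following inequality, which has an equality case for every $N$ and $n$. By the \emph{bush} we mean the family of the $N^{n-1}$ lines $\{(t,tu):t\in R\}$, $u\in R^{n-1}$.

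\begin{thm}[The bush is extremal]\label{thm:bush}
For each $u\in R^{n-1}$ let $L_u$ be a line of slope $u$ and let $w(u)\ge0$. Put $\mu=\sum_uw(u)\Ind_{L_u}$. Then for every convex non-decreasing function $\psi:[0,\infty)\to\mathbb{R}$,
\begin{equation}\label{eq:bush}
\sum_{x\in R^n}\mu(x)\,\psi\bigl(\mu(x)^{1/(n-1)}\bigr)\le\sum_{u\in R^{n-1}}w(u)\sum_{t\in R}\psi\bigl(w(u)^{1/(n-1)}g(t)\bigr).
\end{equation}
Equality holds when the lines form the bush and $w$ is constant.
\end{thm}

For example, $w=1$ and $\psi(z)=z$ give
$$\sum_{x\in R^n}\Bigl(\sum_u\Ind_{L_u}(x)\Bigr)^{n/(n-1)}\le\Lambda(N)\,N^n.$$
This is the inequality of the Kakeya maximal conjecture of~\cite{HW,DharMax} for the directions $(1,u)$, with its exact constant. To state the dual form, let $f^*(\omega)$ be the largest sum of $|f|$ over a line in direction $\omega$, and let $\varphi$ be Euler's function.

\begin{cor}[Best constants in the maximal inequality]\label{cor:max}
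Let $1<\sigma\le n$ and $\beta=(n-1)/(\sigma-1)$. Every $f:R^n\to\mathbb{C}$ satisfies
$$\frac1{N^{n-1}}\sum_{u\in R^{n-1}}f^*(1,u)^\sigma\le\Bigl(\sum_{d\mid N}\frac{\varphi(d)}{d^{\beta}}\Bigr)^{\sigma-1}\sum_{x\in R^n}|f(x)|^\sigma,$$
and the constant is best possible. For $\sigma=n$ it equals $\Lambda(N)^{n-1}$. The inequality remains valid if the left side is replaced by the average of $f^*(\omega)^\sigma$ over all directions $\omega$.
\end{cor}

Thus the best constant is bounded on the powers of a fixed prime exactly when $\sigma<n$, and on all integers $N$ exactly when $\sigma<(n+1)/2$. The case where $N$ is prime and $\sigma=n$ was anticipated in a footnote of~\cite{DharMax}.

\begin{comm}[What is not settled]
We do not know whether $k^{n-1}\kappa(p^k,n)$ converges. By Theorems~\ref{thm:con} and~\ref{thm:const}, its upper limit is at most $2^{n-1}$ times its lower limit. Also, we claim optimality in Corollary~\ref{cor:max} only for the directions $(1,u)$, and not for the average over all directions.
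\end{comm}

\subsection{Proof overview}

Let $N=p^k$ and let $\zeta$ be a primitive $N$-th root of unity. Arsovski~\cite{Ars} sends $t\in R$ to $\zeta^t$, finds a polynomial that vanishes on the image of the set, and reduces it modulo $\zeta-1$. After a shift of coordinates, a line of slope $u$ reduces to the curve $Y_i=(1+X)^{u_i}-1$ over $\F_p$. All the points of the line collapse to the origin, and the reduced polynomial vanishes there to high order along the curve. A Schwartz--Zippel lemma for valuations then gives a contradiction. Dhar~\cite{Dhar} added multiplicities to a linear algebraic version of this argument. We keep this framework. As in~\cite{EOT,DharMax}, we ask for a multiplicity proportional to $f(x)$ at each point $x$. There are three further steps.

First, we also record the vanishing of the derivatives transverse to each line. Bukh and Chao~\cite{BC} use conditions of this kind over finite fields, where they too single out one coordinate. In our setting, $m$ points on a line of slope $u$ give a lower bound for a valuation $v_{u,m}$ of the reduced polynomial. This lets the multiplicities tend to infinity at no cost. In~\cite{Dhar}, multiplicity $b$ replaces $k$ by $k+\log_pb$.

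Second, we replace the polynomials of bounded degree by a span of products
$$X^e\prod_{i=1}^{n-1}Q_{u_i}(Y_i)P(Y_i)^{\alpha_i},$$
with one block of products for each slope $u$. Here $P$ vanishes on all $N$ curves in one coordinate, and $Q_b$ vanishes on all but one. In the valuation $v_{u,m}$ a factor $P$ costs $W(m)$, while a factor $X$ costs only $1$. This is why $W(m)$ appears to the power $n-1$. Lemma~\ref{lem:test} shows that the blocks cannot cancel one another, even when $m$ varies from line to line.

Third, the freedom to vary $m$ allows us to apply the resulting estimate to the level sets of $\mu$. This proves Theorem~\ref{thm:bush} for prime powers. Inequality~\eqref{eq:bush} is preserved under products of rings, so passing to general $N$ loses nothing.

\subsection{Organization of the paper}

Section~\ref{sec:pre} collects elementary facts, and Section~\ref{sec:poly} develops the polynomial method. Section~\ref{sec:pk} proves Theorem~\ref{thm:bush} for prime powers. Section~\ref{sec:N} extends it to all $N$ and deduces Theorem~\ref{thm:set} and Corollary~\ref{cor:max}. Theorems~\ref{thm:con} and~\ref{thm:const} are proved in Sections~\ref{sec:con} and~\ref{sec:const}. Appendix~\ref{ap:local} covers the other local fields.

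\section{Multiplicities, valuations and gcd sums}\label{sec:pre}

\begin{define}[Multiplicity]
A polynomial $F\in K[T_1,\dots,T_n]$ over a field $K$ \emph{vanishes to order $M$} at $\xi\in K^n$ if $F(\xi+T)$ has no monomial of degree less than $M$.
\end{define}

This amounts to $\binom{M+n-1}{n}$ linear conditions on $F$. If it holds, and $H$ is a polynomial map with $H(\eta)=\xi$, then $F\circ H$ vanishes to order $M$ at $\eta$.

For a polynomial $c(X)$, let $\ord c$ be its order of vanishing at $0$, with $\ord 0=\infty$.

\begin{define}[The valuation attached to a curve]
Let $\F$ be a field, $\ell\ge0$, $\gamma=(\gamma_1,\dots,\gamma_\ell)\in\F[X]^\ell$ and $m\ge1$. Each $F\in\F[X,Y_1,\dots,Y_\ell]$ has a unique expansion
$$F=\sum_{\alpha\in\Z_{\ge0}^\ell}F_\alpha(X)\prod_{i=1}^\ell(Y_i-\gamma_i(X))^{\alpha_i}.$$
We set $v_{\gamma,m}(F)=\min_\alpha(\ord F_\alpha+m|\alpha|)$, where $|\alpha|=\alpha_1+\dots+\alpha_\ell$.
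\end{define}

\begin{lem}[Properties of the valuation]\label{lem:val}
\leavevmode
\begin{enumerate}
\item[(a)] $v_{\gamma,m}(FG)=v_{\gamma,m}(F)+v_{\gamma,m}(G)$.
\item[(b)] $v_{\gamma,m}(Y_i-c(X))=\min(m,\ord(\gamma_i-c))$ for $c\in\F[X]$.
\item[(c)] If $\ell\ge1$ and $\gamma'=(\gamma_1,\dots,\gamma_{\ell-1})$, then $v_{\gamma,m}(F)\le v_{\gamma',m}(F|_{Y_\ell=\gamma_\ell})$.
\end{enumerate}
\end{lem}
\begin{proof}
Use the coordinates $X$ and $Z_i=Y_i-\gamma_i(X)$, and give them the weights $1$ and $m$. Then $v_{\gamma,m}(F)$ is the least weight of a monomial of $F$. The lowest weight part of a product is the product of the lowest weight parts, which gives (a). Part (b) follows from $Y_i-c=Z_i+(\gamma_i-c)$. For (c), setting $Z_\ell=0$ only deletes monomials.
\end{proof}

\begin{lem}[Gcd sums for prime powers]\label{lem:gcd}
Let $N=p^k$ and $1\le m\le N$. Then $W(m)=\sum_{t\in R}\min(m,g(t))$. Moreover $W(p^j)=N(1+j(1-1/p))$ for $0\le j\le k$.
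\end{lem}
\begin{proof}
For $0\le j\le k$, exactly $p^j$ residues have $g(t)\ge N/p^j$. Let $1\le i\le N$ and $j=\lceil\log_pi\rceil$. Then the $i$-th largest value of $g$ is $N/p^j$. The number of $t$ with $g(t)\ge i$, or equivalently with $g(t)\ge p^j$, is also $N/p^j$. Summing over $i\le m$ proves the first formula. It also gives $W(p^j)=N+\sum_{l=1}^j(p^l-p^{l-1})N/p^l$, which is the second.
\end{proof}

The product formula for $\Lambda(N)$ follows from the case $j=k$ and the Chinese remainder theorem.

\section{The polynomial method on roots of unity}\label{sec:poly}

In this section $N=p^k$. We first isolate the properties of Arsovski's embedding~\cite{Ars} that we use. A bar denotes reduction modulo the maximal ideal.

\begin{lem}[Embedding $R$ in a valuation ring]\label{lem:embed}
There are a discrete valuation ring $\cO$ with maximal ideal $\fm$ and residue field $\F$, an injection $\iota:R\to\fm$, and polynomials $\Gamma_{a,b}\in\cO[X]$ and $\gamma_b\in\F[X]$ for $a,b\in R$, such that
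\begin{enumerate}
\item[(i)] $\Gamma_{a,b}(\iota(t))=\iota(a+tb)$ for all $t\in R$;
\item[(ii)] $\overline{\Gamma}_{a,b}=\gamma_b$;
\item[(iii)] $\ord(\gamma_b-\gamma_{b'})=g(b-b')$ for $b\ne b'$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\zeta$ be a primitive $p^k$-th root of unity. The ring $\cO=\Z_p[\zeta]$ is a discrete valuation ring with $\fm=\langle\zeta-1\rangle$ and $\F=\F_p$. Represent $b$ by an integer in $\{0,\dots,N-1\}$, and set
$$\iota(t)=\zeta^t-1,\qquad\Gamma_{a,b}=\zeta^a(1+X)^b-1,\qquad\gamma_b=(1+X)^b-1.$$
Then (i) and (ii) are immediate. If $b-b'=cp^j>0$ with $p\nmid c$, then over $\F_p$ the polynomial $\gamma_b-\gamma_{b'}=(1+X)^{b'}\bigl((1+X^{p^j})^c-1\bigr)$ has order $p^j$.
\end{proof}

We apply $\iota$ to points of $R^n$ coordinatewise. For $u\in R^\ell$ we write $v_{u,m}$ for the valuation attached to the curve $(\gamma_{u_1},\dots,\gamma_{u_\ell})$.

\begin{lem}[From a line to a valuation]\label{lem:line}
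Let $E$ be a set of $m\ge1$ points on a line of slope $u\in R^{n-1}$. Suppose that $F\in\cO[X,Y_1,\dots,Y_{n-1}]$ vanishes to order $M(x)$ at $\iota(x)$ for every $x\in E$. Then
$$v_{u,m}(\overline F)\ge\sum_{x\in E}M(x).$$
\end{lem}
\begin{proof}
Let the line be $\{(t,a+tu):t\in R\}$, and put $\Gamma=(\Gamma_{a_i,u_i})_{i=1}^{n-1}$. Expand
$$F(X,Z+\Gamma(X))=\sum_\alpha F_\alpha(X)Z^\alpha,\qquad F_\alpha\in\cO[X].$$
Let $x\in E$ have first coordinate $t_x$. By (i), the map $(X,Z)\mapsto(X,Z+\Gamma(X))$ sends $(\iota(t_x),0)$ to $\iota(x)$. So the displayed polynomial vanishes to order $M(x)$ at $(\iota(t_x),0)$. It follows that $F_\alpha$ vanishes to order $(M(x)-|\alpha|)_+$ at $\iota(t_x)$, where $z_+=\max(z,0)$.

The elements $\iota(t_x)$, $x\in E$, are distinct. Hence $F_\alpha$ is divisible by
$$\prod_{x\in E}(X-\iota(t_x))^{(M(x)-|\alpha|)_+}.$$
This product is monic, so the quotient lies in $\cO[X]$. Since $\iota(t_x)\in\fm$, reduction gives
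$$\ord\overline F_\alpha\ge\sum_{x\in E}M(x)-m|\alpha|.$$
By (ii), the $\overline F_\alpha$ are the coefficients in the expansion that defines $v_{u,m}(\overline F)$.
\end{proof}

We now construct polynomials whose linear combinations cannot have large valuation at every slope.

\begin{define}[The test polynomials]
Let $P(Y)=\prod_{b\in R}(Y-\gamma_b)$ and $Q_b(Y)=P(Y)/(Y-\gamma_b)$, both in $\F[X][Y]$. For $u\in R^\ell$ and $\alpha\in\Z_{\ge0}^\ell$ let
$$B_{u,\alpha}=\prod_{i=1}^\ell Q_{u_i}(Y_i)P(Y_i)^{\alpha_i}.$$
Put $C=\sum_{t\ne0}g(t)$.
\end{define}

We have $P(\gamma_b)=0$, and $Q_{b'}(\gamma_b)=0$ for $b'\ne b$. Property (iii) and Lemmas~\ref{lem:val} and~\ref{lem:gcd} give, for $1\le m\le N$,
\begin{equation}\label{eq:cost}
\ord Q_b(\gamma_b)=C,\qquad v_{u,m}(P(Y_i))=\sum_{b\in R}\min(m,g(u_i-b))=W(m).
\end{equation}
In the last sum the factor $b=u_i$ contributes $m$, which equals $\min(m,g(0))$ because $m\le N$.

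\begin{lem}[The test polynomials do not cancel]\label{lem:test}
Let $F=\sum c_{u,\alpha}B_{u,\alpha}$ be a finite sum over $u\in R^\ell$ and $\alpha\in\Z_{\ge0}^\ell$, whose coefficients $c_{u,\alpha}\in\F[X]$ are not all zero. Then there is a pair $(u,\alpha)$ with $c_{u,\alpha}\ne0$ such that
$$v_{u,m}(F)\le\ord c_{u,\alpha}+W(m)|\alpha|+\ell C\qquad\text{for all }1\le m\le N.$$
\end{lem}
\begin{proof}
We use induction on $\ell$. For $\ell=0$ the polynomial $F$ is its only coefficient, and the statement is trivial.

Let $\ell\ge1$. Among the pairs with a non-zero coefficient, choose one for which $\alpha_\ell$ is least. Write $j$ for its value of $\alpha_\ell$ and $b$ for its value of $u_\ell$. Then $F=P(Y_\ell)^jG$ for a polynomial $G$. The substitution $Y_\ell=\gamma_b$ kills every term of $G$ with $\alpha_\ell>j$ or $u_\ell\ne b$. Therefore
$$G|_{Y_\ell=\gamma_b}=Q_b(\gamma_b)\,F',\qquad F'=\sum_{u',\alpha'}c_{(u',b),(\alpha',j)}B_{u',\alpha'}.$$
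The coefficients of $F'$ are not all zero. Let $(u',\alpha')$ be the pair that the induction hypothesis provides for $F'$, and put $u=(u',b)$ and $\alpha=(\alpha',j)$. By Lemma~\ref{lem:val} and~\eqref{eq:cost},
\begin{align*}
v_{u,m}(F)=jW(m)+v_{u,m}(G)&\le jW(m)+C+v_{u',m}(F')\\
&\le\ord c_{u,\alpha}+W(m)(j+|\alpha'|)+\ell C.\qedhere
\end{align*}
\end{proof}

\section{Kakeya bounds over $\Z/p^k\Z$}\label{sec:pk}

The lemmas of the last section combine into the following estimate. The sets $E_u$ in it may have different sizes.

\begin{prop}[Subsets of lines]\label{prop:key}
Let $N=p^k$ and $f:R^n\to[0,\infty)$. Let $U\subseteq R^{n-1}$, and for each $u\in U$ let $E_u$ be a non-empty subset of a line of slope $u$. Then
$$\sum_{u\in U}\frac{\bigl(\sum_{x\in E_u}f(x)\bigr)^n}{W(|E_u|)^{n-1}}\le\sum_{x\in R^n}f(x)^n.$$
\end{prop}
\begin{proof}
Write $m_u=|E_u|$ and $D_u=\sum_{x\in E_u}f(x)$. Fix $\lambda>0$ and put $M(x)=\lceil\lambda f(x)\rceil$. Let $\mathcal I$ be the set of triples $(u,e,\alpha)\in U\times\Z_{\ge0}\times\Z_{\ge0}^{n-1}$ with
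$$e+W(m_u)|\alpha|+(n-1)C<\lambda D_u.$$
We claim that
\begin{equation}\label{eq:count}
|\mathcal I|\le\sum_{x\in R^n}\binom{M(x)+n-1}{n}.
\end{equation}

Suppose not. For each triple in $\mathcal I$ choose a lift of $X^eB_{u,\alpha}$ to $\cO[X,Y_1,\dots,Y_{n-1}]$. There are more lifts than linear conditions. So some non-trivial linear combination $F$ of the lifts, with coefficients in the fraction field of $\cO$, vanishes to order $M(x)$ at $\iota(x)$ for every $x\in R^n$. Divide by a coefficient of least valuation. The coefficients of the combination then lie in $\cO$, and one of them is a unit.

Hence $\overline F=\sum c_{u,\alpha}B_{u,\alpha}$, where the polynomials $c_{u,\alpha}\in\F[X]$ are not all zero, and $(u,\ord c_{u,\alpha},\alpha)\in\mathcal I$ whenever $c_{u,\alpha}\ne0$. Lemma~\ref{lem:test} now gives a pair $(u,\alpha)$ with $u\in U$ and
$$v_{u,m_u}(\overline F)\le\ord c_{u,\alpha}+W(m_u)|\alpha|+(n-1)C<\lambda D_u.$$
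But Lemma~\ref{lem:line} gives $v_{u,m_u}(\overline F)\ge\sum_{x\in E_u}M(x)\ge\lambda D_u$. This contradiction proves~\eqref{eq:count}.

For $T,V>0$, the simplex $\{(e,\alpha)\in\mathbb{R}_{\ge0}^n:e+V|\alpha|<T\}$ is mapped into itself by rounding every coordinate down. So it contains at least as many lattice points as its volume, which is $T^n/(n!\,V^{n-1})$. Together with~\eqref{eq:count} this gives
$$\sum_{u\in U}\frac{(\lambda D_u-(n-1)C)_+^n}{W(m_u)^{n-1}}\le\sum_{x\in R^n}(\lambda f(x)+n)^n.$$
Divide by $\lambda^n$ and let $\lambda\to\infty$.
\end{proof}

The next reduction is valid for every $N$.

\begin{lem}[Reduction to thresholds]\label{lem:reduce}
If~\eqref{eq:bush} holds for the functions $\psi(z)=(z-\tau)_+$ with $\tau\ge0$, then it holds for every convex non-decreasing $\psi$.
\end{lem}
\begin{proof}
Inequality~\eqref{eq:bush} is linear in $\psi$. It is an equality for constant $\psi$, because $\sum_x\mu(x)=N\sum_uw(u)$. It also involves only finitely many values of $\psi$, so we may replace $\psi$ by its piecewise linear interpolant at those arguments and at $0$. The interpolant is a constant plus a non-negative combination of functions $(z-\tau)_+$.
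\end{proof}

\begin{lem}[The prime power case]\label{lem:pk}
Inequality~\eqref{eq:bush} holds when $N=p^k$.
\end{lem}
\begin{proof}
We may take $\psi(z)=(z-\tau)_+$. Let
$$E=\{x:\mu(x)^{1/(n-1)}>\tau\},\qquad f=\mu^{1/(n-1)}\Ind_E,\qquad E_u=E\cap L_u.$$
Write $m_u=|E_u|$, $D_u=\sum_{x\in E_u}f(x)$ and $z_u=w(u)^{1/(n-1)}$, and let $U=\{u:m_u>0\}$. Put $A=\sum_xf(x)^n$. Since $f^n=\mu f$, H\"older's inequality gives
$$A=\sum_{u\in U}w(u)D_u\le\Bigl(\sum_{u\in U}\frac{D_u^n}{W(m_u)^{n-1}}\Bigr)^{1/n}\Bigl(\sum_{u\in U}w(u)z_uW(m_u)\Bigr)^{(n-1)/n}.$$
The first factor is at most $A^{1/n}$ by Proposition~\ref{prop:key}. Hence $A\le\sum_uw(u)z_uW(m_u)$. The left side of~\eqref{eq:bush} is therefore
$$A-\tau\sum_{x\in E}\mu(x)=A-\tau\sum_uw(u)m_u\le\sum_uw(u)\bigl(z_uW(m_u)-\tau m_u\bigr).$$
Finally, $z_uW(m_u)-\tau m_u$ is the sum of $z_ug(t)-\tau$ over $m_u$ distinct values of $t$. So it is at most $\sum_{t\in R}(z_ug(t)-\tau)_+$.
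\end{proof}

\section{Kakeya bounds over $\Z/N\Z$ for general $N$}\label{sec:N}

Suppose that $N=N_0N_1$ with $N_0$ and $N_1$ coprime, and write $R_i=\Z/N_i\Z$. Then $R=R_0\times R_1$ and $g(t_0,t_1)=g_0(t_0)g_1(t_1)$, where $g_i(t_i)=\gcd(t_i,N_i)$. A line $L_u$ of slope $u=(u_0,u_1)$ is a product $L_u^0\times L_u^1$ of lines of slopes $u_0$ and $u_1$. As in~\cite{DD,Dhar}, the difficulty is that each factor may depend on the whole of $u$. Here convexity removes that difficulty.

\begin{proof}[Proof of Theorem~\ref{thm:bush}]
By Lemma~\ref{lem:pk} and induction on $r$, it is enough to deduce~\eqref{eq:bush} for $N=N_0N_1$ from~\eqref{eq:bush} for $N_0$ and $N_1$. We may take $\psi(z)=(z-\tau)_+$. The function
$$\Phi(y)=y\,\psi(y^{1/(n-1)})=\max\bigl(0,\ y^{n/(n-1)}-\tau y\bigr)$$
is then convex on $[0,\infty)$. For $u_1\in R_1^{n-1}$ define a function on $R_0^n$ by
$$\nu_{u_1}=\sum_{u_0\in R_0^{n-1}}w(u_0,u_1)\Ind_{L^0_{(u_0,u_1)}}.$$

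Fix $x_0\in R_0^n$. For each $u_1$, choose $u_0$ at random with probability proportional to $w(u_0,u_1)\Ind_{L^0_{(u_0,u_1)}}(x_0)$, or arbitrarily if $\nu_{u_1}(x_0)=0$. Let $L'_{u_1}=L^1_{(u_0,u_1)}$. This is a random line of slope $u_1$ in $R_1^n$, and
$$\mu(x_0,x_1)=\E\sum_{u_1}\nu_{u_1}(x_0)\Ind_{L'_{u_1}}(x_1)\qquad\text{for all }x_1\in R_1^n.$$
By Jensen's inequality and~\eqref{eq:bush} for $N_1$,
$$\sum_{x_1}\Phi(\mu(x_0,x_1))\le\sum_{u_1}\sum_{t_1\in R_1}\nu_{u_1}(x_0)\,\psi\bigl(\nu_{u_1}(x_0)^{1/(n-1)}g_1(t_1)\bigr).$$
Now sum over $x_0$. For each pair $(u_1,t_1)$, apply~\eqref{eq:bush} for $N_0$ to $\nu_{u_1}$, with the convex non-decreasing function $z\mapsto\psi(zg_1(t_1))$. The result is
$$\sum_x\Phi(\mu(x))\le\sum_{u_0,u_1}w(u_0,u_1)\sum_{t_0,t_1}\psi\bigl(w(u_0,u_1)^{1/(n-1)}g_0(t_0)g_1(t_1)\bigr),$$
which is~\eqref{eq:bush} for $N$.

For the equality case, note that the point $(t,tu)$ lies on exactly $g(t)^{n-1}$ lines of the bush. So if $w$ is constant, then $\mu(t,tu)^{1/(n-1)}=w^{1/(n-1)}g(t)$. The left side of~\eqref{eq:bush} equals $\sum_uw\sum_{x\in L_u}\psi(\mu(x)^{1/(n-1)})$, and this is the right side.
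\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:set}]
Let $U$ be a set of slopes such that, for each $u\in U$, some line $L_u$ of slope $u$ contains a subset $E_u\subseteq S$ of size $m$. We show that
\begin{equation}\label{eq:U}
|S|\ge\frac{|U|\,m^n}{W(m)^{n-1}}.
\end{equation}
Put $\mu=\sum_{u\in U}\Ind_{L_u}$ and $\mu'=\sum_{u\in U}\Ind_{E_u}$, so that $\mu'\le\mu$. Let $\tau$ be the $m$-th largest value of $g$. Then $\sum_t(g(t)-\tau)_++\tau m=W(m)$. Theorem~\ref{thm:bush} with $w=\Ind_U$ gives
$$\sum_x\mu'(x)^{n/(n-1)}\le\sum_x\mu(x)\bigl(\mu(x)^{1/(n-1)}-\tau\bigr)_++\tau\sum_x\mu'(x)\le|U|\,W(m).$$
Since $\mu'$ is supported on $S$, H\"older's inequality gives
$$|U|\,m=\sum_x\mu'(x)\le|S|^{1/n}\bigl(|U|\,W(m)\bigr)^{(n-1)/n}.$$
This is~\eqref{eq:U}.

For an almost Kakeya set, take $U=R^{n-1}$ and $m=N$. Now let $S$ be $(m,\epsilon)$-Kakeya. The group $\GL_n(R)$ acts transitively on directions. So for a uniformly random linear image of $S$, each slope is admissible for $U$ with probability at least $\epsilon$. Some image therefore allows $|U|\ge\epsilon N^{n-1}$, and we apply~\eqref{eq:U} to it. The last inequality of the theorem is $W(m)\le W(N)$.
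\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:max}]
Let $\sigma'=\sigma/(\sigma-1)$ and $G=\sum_tg(t)^\beta$. Exactly $\varphi(d)$ residues have $g(t)=N/d$, so
$$G^{\sigma-1}=N^{n-1}\Bigl(\sum_{d\mid N}\varphi(d)d^{-\beta}\Bigr)^{\sigma-1}.$$
Since $\beta\ge1$, we may take $\psi(z)=z^\beta$ in~\eqref{eq:bush}. This gives $\sum_x\mu(x)^{\sigma'}\le G\sum_uw(u)^{\sigma'}$. Choose $L_u$ to attain $f^*(1,u)$, and put $w(u)=f^*(1,u)^{\sigma-1}$. Then
$$\sum_uf^*(1,u)^\sigma=\sum_x|f(x)|\mu(x)\le\|f\|_\sigma\Bigl(G\sum_uf^*(1,u)^\sigma\Bigr)^{1/\sigma'}.$$
So $\sum_uf^*(1,u)^\sigma\le G^{\sigma-1}\|f\|_\sigma^\sigma$, as claimed.

To see that the constant is best possible, let $\mu_0(x)$ be the number of lines of the bush through $x$, and take $f=\mu_0^{1/(\sigma-1)}$. The sum of $f$ over each line of the bush is $G$. Hence $\|f\|_\sigma^\sigma=\sum_x\mu_0(x)f(x)=N^{n-1}G$, while $\sum_uf^*(1,u)^\sigma\ge N^{n-1}G^\sigma$.

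The version for all directions follows by applying the inequality to $f\circ T$ and averaging over $T\in\GL_n(R)$.
\end{proof}

\section{Constructing small Kakeya sets}\label{sec:con}

For a function $h:\Z/p^j\Z\to\Z/p^j\Z$ and $t\in\Z/p^j\Z$, let
$$I_h(t)=\{tu-h(u):u\in\Z/p^j\Z\}.$$
The set $\{(t,y):y_1,\dots,y_{n-1}\in I_h(t)\}$ is almost Kakeya. This is the product construction used in~\cite{SS,Dhar}. The next lemma supplies the remaining directions. We give it in full, because the last step of the construction in~\cite{Dhar} does not list the directions whose first coordinate is a non-zero multiple of $p$.

\begin{lem}[Covering all directions]\label{lem:all}
Suppose that for $j=k-1$ and $j=k$ there is a random function $h_j$ on $\Z/p^j\Z$ with $\E|I_{h_j}(t)|\le\rho p^j$ for every $t$. Then $\kappa(p^k,n)\le\theta_p\rho^{n-1}$.
\end{lem}
\begin{proof}
Every direction has, for a unique $i$, a unique representative $\omega$ with $\omega_i=1$ and $\omega_l\in pR$ for all $l<i$. Let $S_i$ be the set of $x\in R^n$ such that
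$$x_l\in p\,I_{h_{k-1}}(x_i\bmod p^{k-1})\quad(l<i),\qquad x_l\in I_{h_k}(x_i)\quad(l>i),$$
where an independent copy of the random function is used for each $l$. Here multiplication by $p$ is regarded as an injection of $\Z/p^{k-1}\Z$ into $R$. The set $S_i$ contains the line in direction $\omega$ given by $x_i=t$ and
$$x_l=t\omega_l-p\,h_{k-1}(\omega_l/p)\quad(l<i),\qquad x_l=t\omega_l-h_k(\omega_l)\quad(l>i).$$
So $S_1\cup\dots\cup S_n$ is Kakeya. By independence,
$$\E|S_i|\le p^k(\rho p^{k-1})^{i-1}(\rho p^k)^{n-i}=p^{kn}\rho^{n-1}p^{1-i}.$$
Sum over $i$.
\end{proof}

We use two choices of $h$. The first is a random $1$-Lipschitz function, as in Caruso's model of random Kakeya sets~\cite{Car}. Taking independent copies in the different coordinates is what produces the power $n-1$.

\begin{lem}[A random function]\label{lem:random}
For every $j\ge0$ there is a random function $h$ on $\Z/p^j\Z$ with
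$$\E|I_h(t)|\le\frac{2p^j}{2+j(1-1/p)}\qquad\text{for every }t.$$
\end{lem}
\begin{proof}
We construct $h$ recursively, so that $\E|I_h(t)|=\rho_jp^j$ for a number $\rho_j$ independent of $t$. We start with $\rho_0=1$. Given the function for $j$, take copies $h^{(0)},\dots,h^{(p-1)}$ of it and uniform elements $e_0,\dots,e_{p-1}$ of $\Z/p^{j+1}\Z$, all independent. Define
$$h(c+pu)=e_c+p\,h^{(c)}(u)\qquad(0\le c<p,\ u\in\Z/p^j\Z).$$
Then $I_h(t)$ is the union of the $p$ independent random sets $tc-e_c+p\,I_{h^{(c)}}(t\bmod p^j)$. Each contains a given point with probability $\rho_j/p$. So $\rho_{j+1}=1-z^p$, where $z=1-\rho_j/p\in[0,1)$. It follows that
$$\frac1{\rho_{j+1}}-\frac1{\rho_j}=\frac1{1-z^p}-\frac1{p(1-z)}=\frac{\sum_{i=1}^{p-1}(1-z^i)}{p(1-z^p)}\ge\frac{p-1}{2p}.$$
The last step uses $(1-z^i)+(1-z^{p-i})\ge1-z^p$. Thus $1/\rho_j\ge1+j(1-1/p)/2$.
\end{proof}

The second choice is Dhar's digit function~\cite[Section~6]{Dhar}, rewritten recursively and with one digit fewer.

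\begin{lem}[A digit function]\label{lem:digit}
Let $s\ge0$ and $j\ge j_s:=p+p^2+\dots+p^s$, where $j_0=0$. There is a function $h$ on $\Z/p^j\Z$ with $|I_h(t)|\le p^{j-s}$ for every $t$.
\end{lem}
\begin{proof}
We first find integers $c_0,\dots,c_{j_s-1}$ with the following property. For every $t\in\Z$ there is an index $i\ge0$ with $i+s\le j_s$ and
\begin{equation}\label{eq:digit}
c_{i+l}\equiv t\pmod{p^{s-l}}\qquad(0\le l<s).
\end{equation}
For $s=0$ take the empty sequence. Given the sequence for $s$, concatenate the $p$ blocks
$$(b+pc_0,\ \dots,\ b+pc_{j_s-1},\ b),\qquad b=0,\dots,p-1.$$
The new sequence has length $p(j_s+1)=j_{s+1}$. Let $t=b+pt'$ with $0\le b<p$, and let $i$ be the index for $t'$ in the old sequence. In block $b$, the entry at position $i+l$ is congruent to $t$ modulo $p^{s+1-l}$ for $0\le l<s$. The position $i+s\le j_s$ is still in block $b$, so its entry is congruent to $t$ modulo $p$. This proves~\eqref{eq:digit} for $s+1$.

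Extend the sequence by zeros to length $j$. For $u=\sum_{l<j}a_lp^l$ with digits $0\le a_l<p$, put $h(u)=\sum_{l<j}c_la_lp^l$. Given $t$, choose $i$ as in~\eqref{eq:digit}. In the sum
$$tu-h(u)=\sum_{l<j}(t-c_l)a_lp^l$$
every term with $l\ge i$ is divisible by $p^{i+s}$. So the sum takes at most $p^i$ values modulo $p^{i+s}$, and at most $p^i\cdot p^{j-i-s}$ values modulo $p^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:con}]
By the Chinese remainder theorem, a product of Kakeya sets over the rings $\Z/p_i^{k_i}\Z$ is a Kakeya set over $\Z/N\Z$. The same is true of almost Kakeya sets. So we may assume that $N=p^k$.

(a) We have $2+(k-1)(1-1/p)\ge\Lambda(p^k)$. By Lemma~\ref{lem:random}, we may therefore take $\rho=2/\Lambda(p^k)$ in Lemma~\ref{lem:all}. The second inequality holds because $\theta_p<2$.

(b) If $k=j_s$, then $\Lambda(p^k)=p^s$. With $h$ from Lemma~\ref{lem:digit}, the almost Kakeya set $\{(t,y):y_1,\dots,y_{n-1}\in I_h(t)\}$ has at most $p^{kn}/p^{s(n-1)}$ points. By Theorem~\ref{thm:set} it cannot have fewer.
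\end{proof}

\section{The leading constant over $\Z/p^k\Z$}\label{sec:const}

Let $N=p^k$. To count almost all directions at once, we rescale the last $n-1$ coordinates. This turns most directions into slopes over a slightly larger ring.

\begin{lem}[Rescaling]\label{lem:rescale}
Let $0\le a<k$, and let $\Omega$ be the set of directions whose first coordinate is not divisible by $p^{a+1}$. Every $f:R^n\to[0,\infty)$ satisfies
$$\sum_{\omega\in\Omega}f^*(\omega)^n\le\bigl(p^k\Lambda(p^{k+a})\bigr)^{n-1}\sum_{x\in R^n}f(x)^n.$$
\end{lem}
\begin{proof}
Let $\tilde R=\Z/p^{k+a}\Z$, and regard multiplication by $p^a$ as an injection $R\to\tilde R$. Define $\tilde f$ on $\tilde R^n$ by
$$\tilde f(t,p^ay)=f(t\bmod p^k,y)\qquad(t\in\tilde R,\ y\in R^{n-1}),$$
and by $\tilde f=0$ elsewhere. Then $\sum\tilde f^n=p^a\sum f^n$.

Let $0\le b\le a$, let $(p^b,u)\in R^n$ be primitive, and let $\tilde u\in\tilde R^{n-1}$ satisfy $p^b\tilde u=p^au$. For $t\in\tilde R$ and $y\in R^{n-1}$, the points
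$$(t+sp^b,\ p^ay+sp^b\tilde u),\qquad0\le s<p^{k+a-b},$$
are distinct and lie on a line of slope $\tilde u$. The values of $\tilde f$ at these points run $p^{a-b}$ times through the values of $f$ on the line $(t\bmod p^k,y)+R(p^b,u)$. Hence
\begin{equation}\label{eq:rescale}
\tilde f^*(1,\tilde u)\ge p^{a-b}f^*(p^b,u).
\end{equation}

The slope $\tilde u$ determines $b$ and $u$. Indeed, if $b\ge1$ then $u$ has a unit coordinate, so in every case $b$ is the least non-negative integer with $p^b\tilde u\in p^a\tilde R^{n-1}$. Conversely, let $\omega\in\Omega$, and let $p^b$ be the highest power of $p$ that divides its first coordinate. Then $\omega$ has exactly $p^b$ representatives of the form $(p^b,u)$, and each of them has $p^{b(n-1)}$ solutions $\tilde u$. So $\omega$ corresponds to $p^{bn}$ slopes, and distinct directions correspond to disjoint sets of slopes. By~\eqref{eq:rescale} and Corollary~\ref{cor:max} over $\tilde R$,
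$$p^{an}\sum_{\omega\in\Omega}f^*(\omega)^n\le\sum_{\tilde u}\tilde f^*(1,\tilde u)^n\le\bigl(p^{k+a}\Lambda(p^{k+a})\bigr)^{n-1}p^a\sum_xf(x)^n.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Counting the representatives in the proof of Lemma~\ref{lem:all} shows that there are $\theta_pN^{n-1}$ directions. The proportion of primitive vectors whose first coordinate is divisible by $p^{a+1}$ is
$$p^{-a-1}\,\frac{1-p^{1-n}}{1-p^{-n}}\le p^{-a-1}.$$
Take $a=\lfloor\log_pk\rfloor$. Then $a<k$ and $|\Omega|\ge(1-1/k)\theta_pN^{n-1}$. If $S$ is Kakeya and $f=\Ind_S$, then $f^*=N$ in every direction. So Lemma~\ref{lem:rescale} gives
$$|S|\ge(1-1/k)\,\theta_p\,N^n\,\Lambda(p^{k+a})^{1-n},$$
which implies the lower bound.

If $k=1+p+\dots+p^s=j_s+1$, then Lemma~\ref{lem:digit} applies to both $j=k-1$ and $j=k$. Lemma~\ref{lem:all} with $\rho=p^{-s}$ gives $\kappa(p^k,n)\le\theta_pp^{-s(n-1)}$. Since $p^s=(1-1/p)k+1/p$, the upper bound follows. The two bounds show that the lower limit is $\theta_p(1-1/p)^{1-n}$, and $\theta_p=(1-p^{-n})/(1-1/p)$.
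\end{proof}

\appendix
\section{Other local fields}\label{ap:local}

Salvatore~\cite{Sal} observed that Lubin--Tate theory provides a substitute for roots of unity over $\F_q[[x]]$. He proved a maximal inequality there with constant $O_{n,q}(k^{n+2})$. The same substitution extends our inequalities, and lowers that constant to the order $k^{n-1}$.

\begin{thm}[Finite quotients of local rings of integers]
Let $R=\prod_{i=1}^rA_i/\langle\varpi_i^{k_i}\rangle$, where $A_i$ is the ring of integers of a non-archimedean local field, with uniformizer $\varpi_i$ and residue field of size $q_i$. Put
$$N=|R|,\qquad g(t)=|R/tR|,\qquad\Lambda=\prod_{i=1}^r\bigl(1+k_i(1-1/q_i)\bigr),$$
and define $W$ from $g$ as before. Then Theorems~\ref{thm:set} and~\ref{thm:bush} hold over $R$, with $\Lambda$ in place of $\Lambda(N)$. Corollary~\ref{cor:max} holds with the best constant $N^{1-n}\bigl(\sum_tg(t)^\beta\bigr)^{\sigma-1}$.
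\end{thm}
\begin{proof}
The arguments of Section~\ref{sec:N} use three facts about $R$: it is a product of its local factors, $t$ is annihilated by exactly $g(t)$ elements, and $\GL_n(R)$ is transitive on directions. These remain true. For a single factor $R=A/\langle\varpi^k\rangle$, Lemma~\ref{lem:gcd} holds with $q$ in place of $p$. The rest of Sections~\ref{sec:poly} and~\ref{sec:pk} depends on $R$ only through Lemma~\ref{lem:embed}. It remains to prove that lemma.

We use the following results of Lubin and Tate~\cite[Theorems~1 and~2]{LT}. There are a formal group law $\mathcal F$ over $A$ and a ring homomorphism $b\mapsto[b]$ from $A$ to the endomorphisms of $\mathcal F$, with
$$[b](X)\equiv bX\pmod{X^2},\qquad[\varpi](X)=\varpi X+X^q.$$
The monic polynomial $[\varpi^k]$ has $N=q^k$ distinct roots. They lie in the maximal ideal $\fm$ of the ring of integers $\cO$ of its splitting field. Under $\mathcal F$ and the maps $[b]$, they form an $A$-module isomorphic to $R$.

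Let $\iota$ be an isomorphism from $R$ to this module, and fix a lift $\tilde b\in A$ of each $b\in R$. Let $\Gamma_{a,b}\in\cO[X]$ be the remainder of the power series $\mathcal F(\iota(a),[\tilde b](X))\in\cO[[X]]$ on Weierstrass division by $[\varpi^k](X)$. The remainder and the series agree at every root $\iota(t)$, which gives (i). Modulo $\fm$ the divisor is $X^N$ and the series is $[\tilde b](X)$. This gives (ii), where $\gamma_b$ is the reduction of $[\tilde b]$ truncated below degree $N$.

For (iii), we have $\mathcal F(X,Y)\equiv X+Y\pmod{XY}$ and $[\tilde b]=\mathcal F([\tilde b'],[\tilde b-\tilde b'])$. So $[\tilde b]-[\tilde b']$ is $[\tilde b-\tilde b']$ times a unit of $A[[X]]$. If $b\ne b'$, then $\tilde b-\tilde b'=c\varpi^j$ with $c$ a unit and $j<k$. Modulo $\fm$ we have $[c\varpi^j](X)=[c](X^{q^j})$, which has order $q^j=g(b-b')$. This order is less than $N$, so the truncation does not affect it.
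\end{proof}

\begin{thebibliography}{99}

\bibitem{Altaf} I.~Altaf, On the measure of neighborhoods of Kakeya and truncated Nikodym sets, arXiv:2611.30622, 2026.

\bibitem{Ars} B.~Arsovski, The $p$-adic Kakeya conjecture, \emph{J. Amer. Math. Soc.} 37 (2024), 69--80.

\bibitem{BC} B.~Bukh and T.-W.~Chao, Sharp density bounds on the finite field Kakeya problem, \emph{Discrete Analysis} 2021:26.

\bibitem{Car} X.~Caruso, Almost all non-archimedean Kakeya sets have measure zero, \emph{Confluentes Math.} 10 (2018), 3--40.

\bibitem{Dhar} M.~Dhar, The Kakeya set conjecture over $\Z/N\Z$ for general $N$, \emph{Advances in Combinatorics} 2024:2.

\bibitem{DharMax} M.~Dhar, Maximal and $(m,\epsilon)$-Kakeya bounds over $\Z/N\Z$ for general $N$, arXiv:2209.11443, 2022.

\bibitem{DD} M.~Dhar and Z.~Dvir, Proof of the Kakeya set conjecture over rings of integers modulo square-free $N$, \emph{Combinatorial Theory} 1 (2021).

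\bibitem{DH} E.~Dummit and M.~Hablicsek, Kakeya sets over non-archimedean local rings, \emph{Mathematika} 59 (2013), 257--266.

\bibitem{Dvir} Z.~Dvir, On the size of Kakeya sets in finite fields, \emph{J. Amer. Math. Soc.} 22 (2009), 1093--1097.

\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan, Extensions to the method of multiplicities, with applications to Kakeya sets and mergers, \emph{SIAM J. Comput.} 42 (2013), 2305--2328.

\bibitem{EOT} J.~Ellenberg, R.~Oberlin and T.~Tao, The Kakeya set and maximal conjectures for algebraic varieties over finite fields, \emph{Mathematika} 56 (2010), 1--25.

\bibitem{FS} R.~J.~Fern\'andez-Delgado and M.~de la Salle, A construction of Kakeya sets in arbitrary dimension, arXiv:2607.14824, 2026.

\bibitem{HW} J.~Hickman and J.~Wright, The Fourier restriction and Kakeya problems over rings of integers modulo $N$, \emph{Discrete Analysis} 2018:11.

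\bibitem{Keich} U.~Keich, On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\mathbb{R}^2$, \emph{Bull. London Math. Soc.} 31 (1999), 213--221.

\bibitem{LT} J.~Lubin and J.~Tate, Formal complex multiplication in local fields, \emph{Ann. of Math.} 81 (1965), 380--387.

\bibitem{Sal} A.~Salvatore, The Kakeya conjecture on local fields of positive characteristic, \emph{Mathematika} 69 (2023), 1--16.

\bibitem{SS} S.~Saraf and M.~Sudan, An improved lower bound on the size of Kakeya sets over finite fields, \emph{Anal. PDE} 1 (2008), 375--379.

\end{thebibliography}

\end{document}
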